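\documentclass[11pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Bohr}{\mathfrak{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
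\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Birch's theorem over $\Z[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the Hardy--Littlewood asymptotic formula, the smooth Hasse principle and weak approximation for the polynomial zeros, of any given large degree, of a form of large rank over $\Z[t]$. The rank required depends only on the degree of the form, although the number of Diophantine equations involved is unbounded. As a consequence, a smooth and everywhere locally soluble hypersurface of degree $d$ in at least $2^{d+3}d^3$ variables over a number field contains a dense set of rational curves defined over that field. The proof rests on a large values theorem for Bohr sets.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Birch \cite{birch} counts the integer zeros of a non-singular form of degree $d$ in more than $(d-1)2^d$ variables. It was extended to number fields by Skinner \cite{skinner} and to $\F_q[t]$ by Lee \cite{lee}. Over $\F_q[t]$ the zeros are rational curves on a hypersurface, and the number of variables needed does not depend on the degree of these curves. This uniformity underlies the geometric work of Browning and Vishe \cite{bv}, and for large $q$ Hase-Liu \cite{haseliu} has recently reduced the number of variables to a quadratic function of $d$. Much less is known over $\Z[t]$. Brandes \cite{brandes} has treated linear polynomials, and Wooley \cite{wooley26} has obtained mean value estimates over $\Z[t]/(t^2)$. For a general form, however, the available methods require more and more variables as the degree of the polynomials grows. In this paper we remove that dependence.

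We work over a number field $K$ of degree $\nu$, with ring of integers $\oo$. Let $F\in\oo[t][x_1,\dots,x_n]$ be a form of degree $d\geq 2$ whose coefficients have degree at most $g$ in $t$.

\begin{definition}
The \emph{Birch rank} of a form in $n$ variables over a field is the codimension in affine $n$-space of the locus where its gradient vanishes. For $z\in\overline K$ let $F_z$ be the specialisation of $F$ at $t=z$, and let $F_\infty$ be the coefficient of $t^g$ in $F$. The \emph{fibre rank} of $F$ is the least Birch rank of the forms $F_z$ with $z\in\PP^1(\overline K)$.
\end{definition}

A non-singular form with constant coefficients (so that $g=0$) has fibre rank $n$. If every hypersurface $F_z=0$ has at worst isolated singularities, then the fibre rank is at least $n-1$.

\begin{definition}
Let $x(t)$ be an $n$-tuple of polynomials of degree at most $m$. The identity
\begin{equation}\label{main equation}
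F(x(t))=0
\end{equation}
is a system of $dm+g+1$ equations in the $n(m+1)$ coefficients of $x(t)$. We write $V_m$ for the variety over $K$ which it defines, and $V_m^\circ$ for the set of \emph{non-singular} solutions, those at which the Jacobian has rank $dm+g+1$.
\end{definition}

Put
\begin{equation}\label{N and R}
N=\nu n(m+1),\qquad R=\nu(dm+g+1).
\end{equation}
A $\Z$-basis of $\oo$ identifies the tuples $x(t)\in\oo[t]^n$ of degree at most $m$ with $\Z^N$. Given a box $\cB\subset[-1,1]^N$, let $\mathcal N_m(B)$ count the solutions of \eqref{main equation} in $\Z^N\cap B\cB$. Our main result is the following.

\begin{theorem}\label{main theorem}
Suppose that $F$ has fibre rank at least $2^{d+3}d^3$. Then for every $m\geq 5g$ there exists $\delta>0$ such that
\begin{equation}\label{asymptotic}
\mathcal N_m(B)=\mathfrak S\mathfrak J B^{N-dR}+O\bigl(B^{N-dR-\delta}\bigr),
\end{equation}
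where the singular series $\mathfrak S$ and singular integral $\mathfrak J$ converge absolutely. Suppose in addition that $V_m^\circ(K_v)\neq\emptyset$ for every place $v$ of $K$. Then $\mathfrak S>0$, we have $\mathfrak J>0$ whenever the interior of $\cB$ contains a non-singular solution, and $V_m^\circ(K)$ is dense in $\prod_vV_m^\circ(K_v)$.
\end{theorem}

\begin{remark}
It is the hypothesis on $F$ which is uniform in $m$; both $\delta$ and the implicit constant may depend on $m$. Some hypothesis on every fibre is to be expected, because $F_z(x(z))=0$ is a linear combination of the equations in \eqref{main equation}.
\end{remark}

To compare this with earlier work, take $K=\Q$ and $g=0$, so that $R=dm+1$. One of the $R$ forms in \eqref{main equation} is $F(x(0))$, which involves only $n$ variables. Birch's theorem for systems, even as refined by Dietmann \cite{dietmann} and Schindler \cite{schindler}, therefore requires $n>(d-1)2^{d-1}R(R+1)$. The method of Rydin Myerson \cite{myerson}, where it applies, requires $n>d2^dR$. For a fixed form, each of these results reaches only finitely many $m$.

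This distinction matters when one looks for rational curves. Koll\'ar \cite{kollar99} showed that, over a local field, every rational point of a smooth proper separably rationally connected variety lies on a rational curve defined over that field. Over a number field it is not known in general whether such a variety, when it has a rational point, contains any rational curve defined over the ground field. On a hypersurface one might first try lines, but these need not exist locally. For even $d$ the hypersurface $x_1^d+\dots+x_{n-1}^d=x_n^d$ contains no real line, and the general bounds for $p$-adic solubility in \cite{wooley98} are doubly exponential in $d$. Since Theorem \ref{main theorem} holds in every degree, we can use Koll\'ar's local curves without knowing what their degrees are.

\begin{corollary}\label{curves}
Let $\cX\subset\PP^{n-1}_K$ be a smooth hypersurface of degree $d\geq2$ with $n\geq 2^{d+3}d^3$, and suppose that $\cX(K_v)\neq\emptyset$ for all $v$. Then $\cX$ contains rational curves defined over $K$. Indeed, the points $\varphi(0)$, as $\varphi$ ranges over the non-constant $K$-morphisms $\PP^1\to\cX$, are dense in $\prod_v\cX(K_v)$.
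\end{corollary}

The proof of Theorem \ref{main theorem} exploits the fact that, although the system \eqref{main equation} has linear combinations of small rank, it has very few of them. We make this precise as follows.

\begin{definition}
A \emph{pencil} is a linear map $\beta\mapsto T_\beta$ from $\Z^R$ to the $L\times M$ integer matrices, extended by linearity to other rings of scalars. We call it \emph{$\theta$-sparse} if for every integer $\rho\geq0$ we have
$$
\dim\{\beta\in\C^R:\rank T_\beta\leq\rho\}\leq\theta\rho.
$$
For $\alpha\in\R^R$ we define the \emph{Bohr set}
$$
\Bohr(\alpha;X,\eta)=\{w\in\Z^M:|w|\leq X,\ \norm{T_\alpha w}\leq\eta\},
$$
and its density $D(\alpha;X)=X^{-M}|\Bohr(\alpha;X,X^{-1})|$.
\end{definition}

For a sparse pencil, few frequencies have a dense Bohr set.

\begin{theorem}\label{large values}
Let $T$ be a $\theta$-sparse pencil and $h$ a positive integer. Let $p$ be a sufficiently large prime and put $X=p^h$. Then for all $\Delta>0$ we have
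$$
\#\{a\in(\Z/X^2\Z)^R:D(a/X^2;X)\geq\Delta\}\ll_{T,h}p^{2R+1}\Delta^{-4\theta}.
$$
\end{theorem}

In applications $h$ is large, so that the factor $p^{2R+1}$ is negligible. The essential feature is that the exponent of $\Delta$ does not involve $R$. For quadratic forms this yields a general result.

\begin{theorem}\label{quadrics}
Let $\Phi_1,\dots,\Phi_R$ be integral quadratic forms in $N$ variables, and suppose that the pencil of Hessian matrices of $\beta_1\Phi_1+\dots+\beta_R\Phi_R$ is $\theta$-sparse for some $\theta<1/8$. Then the number of common zeros in $\Z^N\cap B\cB$ is given by the right-hand side of \eqref{asymptotic}, and the non-singular zeros satisfy the Hasse principle and weak approximation.
\end{theorem}

The hypothesis holds if every non-zero complex linear combination has rank exceeding $8R$. This is the condition of Rydin Myerson \cite{myerson}, except that he needs it only for real combinations. For non-singular systems, Kim and Yeon \cite{kimyeon} have recently shown that $4R+1$ variables suffice. Theorem \ref{quadrics} goes in a different direction, since it allows combinations of bounded rank however large $R$ may be. It is sharp up to the value of the constant. Indeed, a normalised Gauss sum of rank $\rho$ modulo an odd prime $p$ has modulus $p^{-\rho/2}$, so the singular series can converge absolutely only if the pencil is $\tfrac12$-sparse.

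We prove Theorem \ref{large values} in \S\ref{large values section} by exposing the base $p$ digits of $a$ one at a time. The idea of comparing two large values through their difference is the repulsion principle of Rydin Myerson \cite{myerson}, which builds on work of M\"uller and of Bentkus and G\"otze. We use a relative form of it, in which each digit is charged only for the density lost at that digit. The resulting count is in the spirit of the covering arguments of homogeneous dynamics, such as \cite{kklm}.

In \S\ref{weyl section} we bound the exponential sum attached to \eqref{main equation} by a power of the density of a single Bohr set, whose pencil is given by multiplication of polynomials. Here we pass repeatedly to a residue class modulo $p$, translate and rescale, as in Linnik's $p$-adic method \cite{linnik}. The saving at each step comes from a weighted degeneration adapted from Hase-Liu \cite{haseliu}. He uses the rank of the same multiplication pencil over $\F_q[t]$, and observes that its classical counterpart is the density of a Bohr set. We complete the circle method in \S\ref{asymptotic section} and prove Corollary \ref{curves} in \S\ref{curves section}.

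\subsection{Notation}

We write $|\cdot|$ for the supremum norm of a vector, $\norm{\cdot}$ for its distance in this norm to the integer lattice, $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. Boxes have positive volume and sides parallel to the axes. Statements involving $\eps$ hold for every $\eps>0$. Implicit constants may depend on $\eps$, on the polynomials, box or pencil under discussion, and on the auxiliary integers $h$ and $J$. They never depend on $p$ or $B$.

We use two standard facts without further comment. First, an affine variety of dimension $s$ over $\F_p$, defined by $O(1)$ equations of degree $O(1)$ in $O(1)$ variables, has $O(p^s)$ points over $\F_p$. Second, in an algebraic family of cones the dimension is upper semicontinuous. In particular, the dimension of a cone defined over $\Z$ does not increase on reduction modulo a large prime.

\section{The Large Values Theorem}\label{large values section}

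We start with a form of the pigeonhole principle, which lets us recentre and shrink a Bohr set at bounded cost.

\begin{lemma}\label{pigeonhole}
Let $\phi:\Z^M\to\T^L$ be a homomorphism, and let $X,\eta>0$ and $C\geq1$. For any $u\in\R^M$ and $\gamma\in\T^L$, the number of $w\in\Z^M$ with $|w-u|\leq CX$ and $\norm{\phi(w)-\gamma}\leq C\eta$ is at most
$$
(3C)^{M+L}\,\#\{w\in\Z^M:|w|\leq X,\ \norm{\phi(w)}\leq\eta\}.
$$
\end{lemma}

\begin{proof}
Cover the range of each coordinate of $w$ by at most $3C$ intervals of length $X$, and that of each coordinate of $\phi(w)$ by at most $3C$ arcs of length $\eta$. Two solutions lying in the same cell differ by an element of the displayed set.
\end{proof}

\begin{definition}
For $a\in\Z^R$ and integers $k,l\geq0$, write
$$
\Bohr_{k,l}(a)=\Bohr(a/p^{k+l};p^k,p^{-l}),\qquad D_{k,l}(a)=p^{-kM}|\Bohr_{k,l}(a)|.
$$
\end{definition}

These depend only on $a$ modulo $p^{k+l}$, and $p^{-kM}\leq D_{k,l}(a)\leq3^M$. The next lemma shows that the density essentially decreases in each index.

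\begin{lemma}\label{monotone}
For $l\geq1$ we have $\Bohr_{k,l}(a)\subset\Bohr_{k,l-1}(a)$. For $k\geq1$, each residue class modulo $p$ contains $O(|\Bohr_{k-1,l}(a)|)$ elements of the difference set $\Bohr_{k,l}(a)-\Bohr_{k,l}(a)$. In particular $D_{k,l}(a)\ll D_{k-1,l}(a)$.
\end{lemma}

\begin{proof}
The inclusion follows from $\norm{p\gamma}\leq p\norm{\gamma}$. If $w_0+pz$ lies in the difference set, then
$$
|z+w_0/p|\leq2p^{k-1},\qquad\norm{T_az/p^{k+l-1}+T_aw_0/p^{k+l}}\leq2p^{-l},
$$
and Lemma \ref{pigeonhole} bounds the number of such $z$. The difference set contains $\Bohr_{k,l}(a)$, so summing over the $p^M$ classes gives the last assertion.
\end{proof}

We now come to the repulsion estimate. Suppose that two frequencies differ only in their last digit, and that neither loses much density at that digit. Then the difference of the two digits must have small rank.

\begin{lemma}\label{repulsion}
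Let $p\geq5$, $k\geq1$ and $l\geq2$. Suppose that $a-a'=p^{k+l-1}b$ with $b\in\Z^R$, and let $\rho$ be the rank of $T_b$ modulo $p$. Then
$$
p^\rho\ll\frac{D_{k-1,l-1}(a)^2}{D_{k,l}(a)D_{k,l}(a')}.
$$
\end{lemma}

\begin{proof}
Put $\Bohr=\Bohr_{k,l}(a)$ and $\Bohr'=\Bohr_{k,l}(a')$. Both are contained in the set $\Bohr_{k,l-1}(a)=\Bohr_{k,l-1}(a')$, so Lemma \ref{pigeonhole} gives $|\Bohr-\Bohr'|\ll|\Bohr_{k,l-1}(a)|$. Choose $w_0\in\Bohr$ and $w_0'\in\Bohr'$ so that $w_0-w_0'$ has as many representations $w-w'$ as possible, with $w\in\Bohr$ and $w'\in\Bohr'$. Each representation gives a different element $w-w_0=w'-w_0'$ of
$$
\mathcal E=(\Bohr-\Bohr)\cap(\Bohr'-\Bohr').
$$
Hence $|\mathcal E|\gg|\Bohr||\Bohr'|/|\Bohr_{k,l-1}(a)|$.

For $u\in\mathcal E$ we have
$$
\norm{T_bu/p}=\norm{(T_a-T_{a'})u/p^{k+l}}\leq4p^{-l}<p^{-1},
$$
and so $T_bu\equiv0\pmod p$. Thus $\mathcal E$ meets at most $p^{M-\rho}$ residue classes, and Lemma \ref{monotone} gives $|\mathcal E|\ll p^{M-\rho}|\Bohr_{k-1,l}(a)|$. Comparing the two bounds for $|\mathcal E|$, we find that
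$$
p^\rho\ll\frac{D_{k,l-1}(a)D_{k-1,l}(a)}{D_{k,l}(a)D_{k,l}(a')}.
$$
By Lemma \ref{monotone}, both factors in the numerator are $O(D_{k-1,l-1}(a))$.
\end{proof}

When these bounds are multiplied together over all the digits, they telescope.

\begin{proof}[Proof of Theorem \ref{large values}]
For $1\leq s\leq2h$ put $D_s=D_{\lfloor s/2\rfloor,\lceil s/2\rceil}$, so that $D_{2h}(a)=D(a/X^2;X)$. Sort the residues $a$ with $D_{2h}(a)\geq\Delta$ according to the powers of two $\delta_1,\dots,\delta_{2h}$ for which
$$
\delta_s\leq D_s(a)<2\delta_s\qquad(1\leq s\leq2h).
$$
There are $O((\log p)^{2h})=O(p)$ classes. Let $\mathcal A$ be a non-empty class. Then $\delta_1,\delta_2\ll1$, and Lemma \ref{monotone} gives $\delta_{2h-1}\gg\delta_{2h}\gg\Delta$.

Fix $3\leq s\leq2h$ and $a\in\mathcal A$. If $a'\in\mathcal A$ satisfies $a-a'=p^{s-1}b$, then by Lemma \ref{repulsion} the rank $\rho$ of $T_b$ modulo $p$ satisfies $p^\rho\ll(\delta_{s-2}/\delta_s)^2$. Since $T$ is $\theta$-sparse and $p$ is large, there are $O(p^{\theta\rho})$ vectors $b\in\F_p^R$ for which $T_b$ has rank at most $\rho$. The elements of $\mathcal A$ in a given residue class modulo $p^{s-1}$ therefore occupy $O((\delta_{s-2}/\delta_s)^{2\theta})$ residue classes modulo $p^s$. There are $p^{2R}$ classes modulo $p^2$, and so
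$$
|\mathcal A|\ll p^{2R}\prod_{s=3}^{2h}\Bigl(\frac{\delta_{s-2}}{\delta_s}\Bigr)^{2\theta}
=p^{2R}\Bigl(\frac{\delta_1\delta_2}{\delta_{2h-1}\delta_{2h}}\Bigr)^{2\theta}\ll p^{2R}\Delta^{-4\theta}.
$$
Summing over the classes $\mathcal A$ completes the proof.
\end{proof}

\section{Weyl-type estimates}\label{weyl section}

Let $\Phi=(\Phi_1,\dots,\Phi_R)$ be a system of integral forms of degree $d$ in $N$ variables. For $B\geq1$ define
$$
\sigma(\alpha;B)=\sup_{\cB,\psi}B^{-N}\Bigl|\sum_{x\in\Z^N\cap B\cB}e\bigl(\alpha\cdot\Phi(x)+\psi(x)\bigr)\Bigr|,
$$
where the supremum is over boxes $\cB\subset[-1,1]^N$ and real polynomials $\psi$ of degree less than $d$. This function of $\alpha$ is lower semicontinuous, hence measurable.

\begin{definition}
We call $\omega$ an \emph{admissible exponent} for $\Phi$ if for all $B\geq1$ and $\lambda>0$ we have
$$
\meas\{\alpha\in\T^R:\sigma(\alpha;B)\geq\lambda\}\ll B^{-dR+\eps}\lambda^{-\omega}.
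$$
\end{definition}

The circle method will succeed as soon as there is an admissible exponent smaller than one. We regard \eqref{main equation} as a system of $R$ integral forms in $N$ variables, with $N$ and $R$ as in \eqref{N and R}. This section is devoted to the following result.

\begin{theorem}\label{admissible}
\begin{enumerate}[(i)]
\item A system of quadratic forms whose Hessian pencil is $\theta$-sparse has admissible exponent $8\theta$.
\item If $F$ has fibre rank $r\geq1$ and $m\geq5g$, then the forms of the system \eqref{main equation} are linearly independent, and $2^{d+3}d(d-1)^2/r$ is an admissible exponent for this system.
\end{enumerate}
\end{theorem}

Write $\Gamma(y_1,\dots,y_d)=\partial_{y_1}\dotsm\partial_{y_d}\Phi$ for the multilinear map attached to $\Phi$, and $\mathbf e_1,\dots,\mathbf e_N$ for the standard basis of $\Z^N$. Let $\cY(\alpha;U,\eta)$ be the set of $y=(y_1,\dots,y_{d-1})\in(\Z^N)^{d-1}$ with
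$$
|y|\leq U,\qquad\norm{\alpha\cdot\Gamma(y,\mathbf e_i)}\leq\eta\quad(1\leq i\leq N),
$$
and put $P(\alpha;U,\eta)=U^{-(d-1)N}|\cY(\alpha;U,\eta)|$. Weyl differencing and Davenport's shrinking lemma give
\begin{equation}\label{weyl}
\sigma(\alpha;B)^{2^{d-1}}\ll B^\eps P(\alpha;U,U^{d-1}B^{-d})\qquad(1\leq U\leq B).
\end{equation}
This is proved in \cite[Lemmas 2.1--2.4]{birch}. The lower order terms $\psi$ disappear in the differencing; see also \cite[\S3]{myerson}.

Our first lemma reduces the search for admissible exponents to a comparison between $P$ and the density of a Bohr set.

\begin{lemma}\label{transfer}
Let $T$ be a $\theta$-sparse pencil with parameter space $\Z^R$, and let $\kappa>0$ and $A\geq0$. Suppose that for every positive integer $J$, every sufficiently large prime $p$ and every $\alpha\in\R^R$ we have
\begin{equation}\label{comparison}
P(\alpha;p^J,X^{-1})\ll p^AD(\alpha;X)^\kappa,\qquad\text{where }X=p^{(d-1)J}.
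\end{equation}
Then $2^{d+1}\theta/\kappa$ is an admissible exponent for $\Phi$.
\end{lemma}

\begin{proof}
Fix $J$ and put $h=(d-1)J$. Since $\sigma\ll1$, we may assume that $B$ is large. Choose a prime $p$ with $\tfrac12B^{d/(2h)}\leq p\leq B^{d/(2h)}$. Then $X^2\leq B^d\ll X^2$ and $p^J\leq B$.

Given $\alpha$, choose $a\in\Z^R$ with $|\alpha-a/X^2|\leq X^{-2}$. When $|y|\leq p^J$ we have $|\Gamma(y,\mathbf e_i)|\ll X$, so that
$$
\cY(\alpha;p^J,XB^{-d})\subset\cY(a/X^2;p^J,CX^{-1})
$$
for some $C\ll1$. We remove the constant $C$ by applying Lemma \ref{pigeonhole} in the variable $y_1$. From \eqref{weyl} and \eqref{comparison} we then obtain
$$
\sigma(\alpha;B)^{2^{d-1}}\ll B^\eps p^AD(a/X^2;X)^\kappa.
$$
Each $a$ accounts for a set of $\alpha$ of measure $O(B^{-dR})$. By Theorem \ref{large values}, the set on which $\sigma(\alpha;B)\geq\lambda$ therefore has measure
$$
\ll B^{-dR}p^{2R+1}\bigl(B^\eps p^A\lambda^{-2^{d-1}}\bigr)^{4\theta/\kappa}.
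$$
As $p\leq B^{1/J}$, the lemma follows on taking $J$ large in terms of $\eps$.
\end{proof}

When $d=2$ and $T$ is the Hessian pencil we have $P(\alpha;X,X^{-1})=D(\alpha;X)$. Part (i) of Theorem \ref{admissible} is thus the case $\kappa=1$ of Lemma \ref{transfer}.

For the rest of the section $\Phi$ is the system \eqref{main equation}, the form $F$ has fibre rank $r\geq1$, and $m\geq5g$. Let $\cP_k$ be the lattice of polynomials in $\oo[t]$ of degree at most $k$. As its basis we take the products of $1,t,\dots,t^k$ with our fixed $\Z$-basis of $\oo$. Thus $\Z^N=\cP_m^n$ and $\Z^R=\cP_{dm+g}$. Put $\mu=(d-1)m+g$, and for $y\in(\cP_m^n)^{d-1}$ define
$$
G_i(y)=\partial_{y_1}\dotsm\partial_{y_{d-1}}\frac{\partial F}{\partial x_i}\in\cP_\mu\qquad(1\leq i\leq n).
$$
Then $\Gamma(y,x)=\sum_iG_i(y)x_i$. The inequalities defining $\cY(\alpha;U,\eta)$ say that $\norm{\alpha\cdot(vG_i(y))}\leq\eta$ for every $i$ and every basis element $v$ of $\cP_m$.

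\begin{definition}
The \emph{multiplication pencil} $T$ assigns to $\beta$ the matrix of the bilinear form $(v,w)\mapsto\beta\cdot(vw)$ on $\cP_{m-2g}\times\cP_{\mu+2g}$. Here $L=\nu(m-2g+1)$ and $M=\nu(\mu+2g+1)$.
\end{definition}

If $v$ is a basis element of $\cP_{m-2g}$ and $0\leq u\leq2g$, then $t^uv$ is a basis element of $\cP_m$. Hence
\begin{equation}\label{into Bohr}
\norm{T_\alpha(t^uG_i(y))}\leq\eta\qquad(y\in\cY(\alpha;U,\eta),\ 0\leq u\leq2g,\ 1\leq i\leq n).
\end{equation}

\begin{lemma}\label{hankel}
The multiplication pencil is $2d$-sparse.
\end{lemma}

\begin{proof}
Since $\oo\otimes\C\cong\C^\nu$, the pencil splits over $\C$ into $\nu$ diagonal blocks with independent parameters. Ranks and dimensions add over the blocks, so we may suppose that $\nu=1$. Then $L\leq M$ and $R=L+M-1$. The hypothesis $m\geq5g$ gives $R\leq2dL$, which deals with the locus of rank $L$.

Now let $\beta$ be a smooth point of the locus of rank exactly $\rho<L$. The two kernels of the bilinear form have dimensions $L-\rho$ and $M-\rho$. By the usual description of the tangent space to a determinantal variety, every tangent vector at $\beta$ annihilates $vw$ whenever $v$ and $w$ lie in these kernels. The non-zero polynomials in a space of dimension $s$ have exactly $s$ different degrees. The products $vw$ therefore have at least $(L-\rho)+(M-\rho)-1=R-2\rho$ different degrees, and so the tangent space has dimension at most $2\rho$.
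\end{proof}

To verify \eqref{comparison} we need to know that the $G_i(y)$ rarely all lie in a given subspace modulo $p$. Let $p$ be a large prime and $\Bbbk=\overline\F_p$. Then $\oo\otimes\Bbbk\cong\Bbbk^\nu$, and $F$ gives rise to $\nu$ forms over $\Bbbk[t]$. Each of these has fibre rank at least $r$. Indeed, the points of $\PP^1_\oo$ at which the Birch rank is smaller than $r$ form a closed set which misses the generic fibre, and which therefore lies over finitely many primes.

The next lemma is a multilinear variant of the degeneration in \cite[\S4]{haseliu}. We write $[t^j]$ for the functional which extracts the coefficient of $t^j$.

\begin{lemma}\label{degeneration}
Let $F$ be a form of degree $d<p$ over $\Bbbk[t]$ such that $F_0$ has Birch rank at least $r$. Let $\mathcal J\subset\{0,1,\dots,(d-1)m\}$, and for each $j\in\mathcal J$ let $\lambda_j$ be the sum of $[t^j]$ and a linear combination of the $[t^{j'}]$ with $j'<j$. Then the equations
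\begin{equation}\label{pivot equations}
\lambda_j(G_i(y))=0\qquad(j\in\mathcal J,\ 1\leq i\leq n)
\end{equation}
define a variety of codimension at least $r|\mathcal J|/(d-1)$ in the space of $y$ of degree at most $m$.
\end{lemma}

\begin{proof}
Write $y_k=\sum_{a=0}^my_{k,a}t^a$ with $y_{k,a}\in\Bbbk^n$, and let $G_i^0$ be the multilinear forms attached to $F_0$. The equations $G_1^0=\dots=G_n^0=0$ define a cone $Z^0\subset(\Bbbk^n)^{d-1}$. Its intersection with the diagonal is the locus $\nabla F_0=0$, so $\codim Z^0\geq r$.

Give the entries of $y_{k,a}$ the weight $\Omega a-(d-1)a^2-2ka$, where $\Omega$ is a large integer. Each term of $\lambda_j(G_i(y))$ is multilinear in some $y_{1,a_1},\dots,y_{d-1,a_{d-1}}$ with $a_1+\dots+a_{d-1}\leq j$. Raising $a_k$ from $a$ to $a+1$ increases the weight by
$$
\Omega-(d-1)-2\bigl((d-1)a+k\bigr).
$$
These increments are positive, they decrease with $a$, and they are distinct for distinct pairs $(a,k)$. The weight is therefore greatest for a unique tuple, obtained by using the $j$ largest increments, namely
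$$
a_k=a_k(j)=\Bigl\lfloor\frac{j+d-1-k}{d-1}\Bigr\rfloor\qquad(1\leq k\leq d-1).
$$
These integers lie between $0$ and $m$ and have sum $j$. The corresponding terms thus arise only from $[t^j]$ and $F_0$, and their sum is
\begin{equation}\label{initial}
G_i^0\bigl(y_{1,a_1(j)},\dots,y_{d-1,a_{d-1}(j)}\bigr).
\end{equation}

Rescaling the variables according to their weights gives a family of cones whose general member is isomorphic to the variety \eqref{pivot equations}, and whose limiting equations are given by \eqref{initial}. By semicontinuity, it suffices to bound the codimension of the common zeros of the forms \eqref{initial}. Retain only those $j$ in the most popular residue class modulo $d-1$. For each $k$ the indices $a_k(j)$ are then distinct. We obtain at least $|\mathcal J|/(d-1)$ copies of $Z^0$ in disjoint sets of variables, as required.
\end{proof}

We now treat an arbitrary subspace. When $g=0$ this is almost immediate. In general, subspaces of small codimension need a separate argument, and it is for these that we need every fibre to have large rank.

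\begin{lemma}\label{subspace}
Let $p$ be large, and let $H$ be a subspace of $\cP_{\mu+2g}\otimes\Bbbk$ of codimension $c$. Then the variety
$$
Z_H=\{y\in(\cP_m^n\otimes\Bbbk)^{d-1}:t^uG_i(y)\in H\text{ for }0\leq u\leq2g,\ 1\leq i\leq n\}
$$
has codimension at least $rc/(2(d-1))$.
\end{lemma}

\begin{proof}
Let $s\in\Bbbk^\times$ act on $\oo\otimes\Bbbk\cong\Bbbk^\nu$ as multiplication by $(s,s^2,\dots,s^\nu)$. Applying this action to $y_1$ shows that $Z_H\cong Z_{s\cdot H}$. As $s\to0$, the subspace $s\cdot H$ tends in the Grassmannian to a fixed point of the action, that is, to a direct sum of subspaces of the $\nu$ components. By semicontinuity we may replace $H$ by this limit. Then $Z_H$ is a product over the components, so we may suppose that $\nu=1$.

We now write $\cP_k$ for the polynomials over $\Bbbk$ of degree at most $k$, viewed as sections of $\cO(k)$ on $\PP^1$. Let
$$
W=\{w\in\cP_\mu:w\cP_{2g}\subset H\},
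$$
and let $c_0$ be the codimension of $W$ in $\cP_\mu$. Then $Z_H$ is defined by the conditions $G_i(y)\in W$, and $H$ contains the span $W\cP_{2g}$.

Suppose first that $c_0\geq2g$. If $W\neq0$ then $\dim W\cP_{2g}\geq\dim W+2g$, so $c\leq c_0\leq2(c_0-g)$. If $W=0$ then $c_0=\mu+1$, and since $\mu\geq4g$ we again have $c\leq\mu+2g+1\leq2(c_0-g)$. Choose a basis of the annihilator of $W$ whose members have distinct highest indices $j$. At most $g$ of these indices exceed $(d-1)m$. Lemma \ref{degeneration} now gives
$$
\codim Z_H\geq\frac{r(c_0-g)}{d-1}\geq\frac{rc}{2(d-1)}.
$$

Suppose next that $c_0<2g$, so that $W\neq0$. Let $E$ be the divisor of common zeros of $W$ on $\PP^1$. Then $\deg E\leq c_0$. The kernel of the surjection $W\otimes\cO\to\cO(\mu)(-E)$ is a vector bundle of rank $\mu-c_0$ and degree at least $-\mu$, with no non-zero sections. It is therefore a sum of line bundles of negative degree, each of degree at least $-c_0-1\geq-2g$. Its twist by $\cO(2g)$ has vanishing $H^1$, so $W\cP_{2g}$ consists of all elements of $\cP_{\mu+2g}$ which vanish on $E$. Hence $c\leq\deg E$.

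For $y\in Z_H$ every $G_i(y)$ vanishes on $E$. Let $z$ be a point of $E$ of multiplicity $k$. After a change of coordinate on $\PP^1$ we may take $z=0$. Lemma \ref{degeneration} with $\mathcal J=\{0,\dots,k-1\}$ then shows that the conditions at $z$ have codimension at least $rk/(d-1)$. These conditions involve only the first $k$ Taylor coefficients of $y$ at $z$. As $\deg E\leq m$, the coefficients attached to the different points of $E$ are independent. The codimensions therefore add, and $\codim Z_H\geq r\deg E/(d-1)\geq rc/(d-1)$.
\end{proof}

We are now ready for the $p$-adic iteration. At each step the $G_i(y)$ span a certain subspace modulo $p$. A small subspace produces a saving by Lemma \ref{subspace}, while a large one contributes many points to the Bohr set.

\begin{lemma}\label{iteration}
The estimate \eqref{comparison} holds for the multiplication pencil, with $\kappa=r/(2(d-1)^2)$ and $A=\kappa(d-1)(M+L)$.
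\end{lemma}

\begin{proof}
Put $q=p^{d-1}$, so that $X=q^J$, and write
$$
\cY_j=\cY(q^j\alpha;p^{J-j},X^{-1})\qquad(0\leq j\leq J).
$$
For $j<J$, each residue class modulo $p$ contains $O(|\cY_{j+1}|)$ elements of $\cY_j$. To see this, write $y_1=\xi_1+pz_1$ and fix the other variables. By Lemma \ref{pigeonhole}, at the cost of a bounded factor we may replace $y_1$ by $pz_1$ with $|z_1|\leq p^{J-j-1}$. Do the same with $y_2,\dots,y_{d-1}$ in turn. By multilinearity, the resulting conditions say that $(z_1,\dots,z_{d-1})\in\cY_{j+1}$.

Let $\mathcal W_j\subset\Z^M$ be the set of all $t^uG_i(y)$ with $y\in\cY_j$, $0\leq u\leq2g$ and $1\leq i\leq n$. Let $H_j$ be the span of its reduction modulo $p$, and let $c_j$ be the codimension of $H_j$. The reduction of $\cY_j$ lies in $Z_{H_j}$, so Lemma \ref{subspace} gives
$$
|\cY_j|\ll q^{N-\kappa c_j}|\cY_{j+1}|.
$$
Since $|\cY_J|\ll1$, on writing $c=c_0+\dots+c_{J-1}$ we obtain
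\begin{equation}\label{P bound}
P(\alpha;p^J,X^{-1})\ll q^{-\kappa c}.
\end{equation}

For each $j<J$ choose $w_{j,1},\dots,w_{j,M-c_j}\in\mathcal W_j$ which are linearly independent modulo $p$. Then $|q^jw_{j,l}|\ll X$, and \eqref{into Bohr} gives $\norm{T_\alpha(q^jw_{j,l})}\leq X^{-1}$. Consider the sums
$$
w=\sum_{j=0}^{J-1}\ \sum_{l=1}^{M-c_j}b_{j,l}\,q^jw_{j,l}\qquad(0\leq b_{j,l}<q).
$$
These are distinct. For suppose that two different choices $b,b'$ give the same sum, and let $j$ be the least index at which they differ. Then $\sum_l(b_{j,l}-b'_{j,l})w_{j,l}\equiv0\pmod q$. Independence modulo $p$ forces $b_{j,l}\equiv b'_{j,l}\pmod q$ for all $l$, a contradiction.

We have thus found $X^Mq^{-c}$ vectors with $|w|\ll qX$ and $\norm{T_\alpha w}\ll qX^{-1}$. By Lemma \ref{pigeonhole},
$$
q^{-c}\ll q^{M+L}D(\alpha;X).
$$
Substituting this into \eqref{P bound} gives the lemma.
\end{proof}

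\begin{proof}[Proof of Theorem \ref{admissible}]
Part (i) has already been established. The exponent in part (ii) follows from Lemmas \ref{transfer}, \ref{hankel} and \ref{iteration}. Suppose finally that $b\cdot\Phi=0$ for some non-zero $b\in\Z^R$. Then $T_b$ annihilates every $t^uG_i(y)$. By Lemma \ref{hankel} we have $T_b\neq0$, so for large $p$ the kernel $H$ of $T_b$ over $\Bbbk$ is a proper subspace for which $Z_H$ is the whole space. This contradicts Lemma \ref{subspace}.
\end{proof}

\section{The Asymptotic Formula}\label{asymptotic section}

We return to an arbitrary system $\Phi$ of $R$ integral forms of degree $d$ in $N$ variables. In order to accommodate congruence conditions, we allow lower order terms.

\begin{definition}
Let $f$ be a system of integer polynomials with leading forms $\Phi$, and let $\cB\subset[-1,1]^N$ be a box. Put
$$
S(q,a)=q^{-N}\sum_{x\bmod q}e\bigl(a\cdot f(x)/q\bigr),\qquad I(\gamma)=\int_\cB e\bigl(\gamma\cdot\Phi(x)\bigr)\intd x.
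$$
The \emph{singular series} and \emph{singular integral} are
$$
\mathfrak S=\sum_{q=1}^\infty\ \sum_{\substack{a\bmod q\\(a,q)=1}}S(q,a),\qquad\mathfrak J=\int_{\R^R}I(\gamma)\intd\gamma.
$$
\end{definition}

\begin{theorem}\label{circle}
Suppose that the forms $\Phi_i$ are linearly independent and that $\Phi$ has an admissible exponent $\omega<1$. Then $\mathfrak S$ and $\mathfrak J$ converge absolutely, and for some $\delta>0$ the number of zeros of $f$ in $\Z^N\cap B\cB$ is
$$
\mathfrak S\mathfrak JB^{N-dR}+O\bigl(B^{N-dR-\delta}\bigr).
$$
We have $\mathfrak S>0$ if $f$ has a non-singular zero in $\Z_p^N$ for every $p$, and $\mathfrak J>0$ if $\Phi$ has a non-singular zero in the interior of $\cB$. The non-singular zeros of $\Phi$ satisfy the Hasse principle and weak approximation.
\end{theorem}

Let $\M(Q)$ be the set of $\alpha\in\T^R$ with $\norm{\alpha-a/q}\leq QB^{-d}$ for some $q\leq Q$ and $a\in\Z^R$. We begin with the minor arcs, where the pointwise part of the argument is that of \cite{dietmann, schindler}.

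\begin{lemma}\label{minor}
Under the hypotheses of Theorem \ref{circle} there exists $\tau>0$ such that
$$
\int_{\T^R\setminus\M(Q)}\sigma(\alpha;B)\intd\alpha\ll B^{-dR+\eps}Q^{-\tau}\qquad(1\leq Q\leq B).
$$
\end{lemma}

\begin{proof}
We first show that there is $\tau_1>0$ for which
\begin{equation}\label{pointwise}
\sigma(\alpha;B)\ll B^\eps Q^{-\tau_1}\qquad(\alpha\notin\M(Q)).
\end{equation}
Let $U$ be a small constant multiple of $Q^{1/((d-1)R)}$. We may assume that $U\geq1$, as \eqref{pointwise} is trivial otherwise. Consider the vectors $\Gamma(y,\mathbf e_i)$ with $y\in\cY(\alpha;U,U^{d-1}B^{-d})$. They have size $O(U^{d-1})$. If $R$ of them are linearly independent, with determinant $\pm q$, then $q\ll U^{(d-1)R}$, and Cramer's rule gives $\norm{q\alpha}\ll U^{(d-1)R}B^{-d}$. By our choice of $U$, this places $\alpha$ in $\M(Q)$.

For $\alpha\notin\M(Q)$ the vectors are therefore all orthogonal to some non-zero $b\in\Z^R$. Since $b\cdot\Phi\neq0$, one of the polynomials $b\cdot\Gamma(y,\mathbf e_i)$ is non-zero. It has $O(U^{(d-1)N-1})$ integer zeros with $|y|\leq U$, uniformly in $b$. Thus $P(\alpha;U,U^{d-1}B^{-d})\ll U^{-1}$, and \eqref{pointwise} follows from \eqref{weyl}.

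Let $\lambda_0$ be the supremum of $\sigma(\alpha;B)$ outside $\M(Q)$. The integral in the lemma is at most
$$
\int_0^{\lambda_0}\meas\{\alpha:\sigma(\alpha;B)\geq\lambda\}\intd\lambda\ll B^{-dR+\eps}\lambda_0^{1-\omega},
$$
so we may take $\tau=(1-\omega)\tau_1$.
\end{proof}

Write $E(\alpha)=B^{-N}\sum_{x\in\Z^N\cap B\cB}e(\alpha\cdot f(x))$, so that $|E(\alpha)|\leq\sigma(\alpha;B)$. Splitting the sum into residue classes modulo $q$ and comparing each with an integral gives the usual approximation
\begin{equation}\label{major approx}
E(a/q+\gamma B^{-d})=S(q,a)I(\gamma)+O\bigl(q(1+|\gamma|)/B\bigr)\qquad(q\leq B).
\end{equation}
We can bound the tails of $\mathfrak S$ and $\mathfrak J$ by applying Lemma \ref{minor} with $B$ equal to a fixed power of $Q$.

\begin{lemma}\label{tails}
Under the hypotheses of Theorem \ref{circle} there exists $\tau'>0$ such that
$$
\sum_{Q<q\leq2Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}|S(q,a)|+\int_{Q<|\gamma|\leq2Q}|I(\gamma)|\intd\gamma\ll Q^{-\tau'}\qquad(Q\geq1).
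$$
\end{lemma}

\begin{proof}
We may assume that $Q$ is large. Take $B=Q^{R+3}$, and fix $0<\gamma_0\leq1$ such that $|I(\gamma)|\gg1$ for $|\gamma|\leq\gamma_0$. As $a/q$ runs over the reduced fractions with $Q<q\leq2Q$, the boxes $\{a/q+\gamma B^{-d}:|\gamma|\leq\gamma_0\}$ are disjoint from one another and from $\M(Q)$. Integrating \eqref{major approx} over them shows that the double sum is
$$
\ll B^{dR}\int_{\T^R\setminus\M(Q)}\sigma(\alpha;B)\intd\alpha+Q^{R+2}/B.
$$
The points $\gamma B^{-d}$ with $Q<|\gamma|\leq2Q$ also lie outside $\M(Q)$. Hence \eqref{major approx} with $q=1$ gives the same bound for the integral. By Lemma \ref{minor}, this bound is $O(Q^{-\tau+\eps}+Q^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Absolute convergence follows from Lemma \ref{tails}. The number of zeros is $B^N\int_{\T^R}E(\alpha)\intd\alpha$. Take $Q=B^{1/(2R+5)}$ with $B$ large. The boxes which make up $\M(Q)$, one for each reduced fraction, are then disjoint and have total measure $O(Q^{2R+1}B^{-dR})$. By \eqref{major approx} and Lemma \ref{tails},
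$$
\int_{\M(Q)}E(\alpha)\intd\alpha=B^{-dR}\bigl(\mathfrak S\mathfrak J+O(Q^{-\tau'}+Q^{2R+3}/B)\bigr).
$$
Together with Lemma \ref{minor}, this gives the asymptotic formula.

By multiplicativity and orthogonality, $\mathfrak S$ is the absolutely convergent product of the densities
$$
\lim_{k\to\infty}p^{-k(N-R)}\#\{x\bmod p^k:f(x)\equiv0\bmod p^k\}.
$$
By Hensel's lemma, such a density is positive when $f$ has a non-singular zero in $\Z_p^N$. The function $I$ is the Fourier transform of the image under $\Phi$ of Lebesgue measure on $\cB$. As $I$ is integrable, this measure has a continuous density, whose value at the origin is $\mathfrak J$. If $\Phi$ has a non-singular zero in the interior of $\cB$, then the implicit function theorem bounds this density below by a positive constant near the origin.

Finally, suppose that $\Phi$ has a non-singular zero $x_v$ over each completion of $\Q$, and let $S$ be a finite set of primes. We wish to approximate $x_\infty$ and the $x_p$ with $p\in S$. After multiplying these points by a common positive integer, and rescaling the others individually, we may assume that every $x_p$ lies in $\Z_p^N$. Let $q=\prod_{p\in S}p^k$ with $k$ large, and choose $\xi\in\Z^N$ with $\xi\equiv x_p\pmod{p^k}$ for $p\in S$. The system $f(z)=\Phi(qz+\xi)$ has a non-singular zero in every $\Z_p^N$. Its leading forms $q^d\Phi$ have admissible exponent $\omega$, because $\alpha\mapsto q^d\alpha$ preserves the measure on $\T^R$.

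Choose $C>|x_\infty|$, and let $\cB$ be a small box centred at $x_\infty/C$. By what we have proved, $f$ has an integer zero $z\in B\cB$ for all large $B$. Take $B=Cb/q$, where $b\equiv1\pmod q$ is a large integer. Then $(qz+\xi)/b$ is a rational zero of $\Phi$ which is as close as we please to $x_\infty$ and to each $x_p$ with $p\in S$. Being close to $x_\infty$, it is non-singular.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main theorem} and \ref{quadrics}]
In both cases Theorem \ref{admissible} supplies an admissible exponent smaller than one. The forms are linearly independent, by Theorem \ref{admissible}(ii) in the first case and by the definition of sparseness with $\rho=0$ in the second. Thus Theorem \ref{circle} applies. For Theorem \ref{main theorem} it remains to note that our integral system is the restriction of scalars of the system defining $V_m$. Its non-singular zeros over $\Q$, $\Q_p$ and $\R$ are the points of $V_m^\circ(K)$, $\prod_{v\mid p}V_m^\circ(K_v)$ and $\prod_{v\mid\infty}V_m^\circ(K_v)$ respectively.
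\end{proof}

\section{Rational curves on hypersurfaces}\label{curves section}

Let $\cX$ be as in Corollary \ref{curves}, defined by a form $F\in\oo[x_1,\dots,x_n]$. Here $g=0$ and the fibre rank is $n$, so Theorem \ref{main theorem} holds for every $m$. Our task is to find one degree $m$ in which suitable local curves exist at all places.

\begin{definition}
A non-constant morphism $\varphi:\PP^1\to\cX$ is \emph{free} if $\varphi^*T_\cX$ is a sum of line bundles of non-negative degree.
\end{definition}

Freeness is an open condition in families, and it is preserved by composition with $t\mapsto t^k$. A morphism of degree $m$ is represented by a point $x(t)$ of $V_m$ whose entries, viewed as sections of $\cO(m)$, have no common zero. The following standard observation holds over any field over which $\cX$ is smooth.

\begin{lemma}\label{free lemma}
If $x(t)$ represents a free morphism $\varphi$ of degree $m$, then $x(t)$ is a non-singular solution of \eqref{main equation}.
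\end{lemma}

\begin{proof}
As $\cX$ is smooth, the map $\cO(m)^n\to\cO(dm)$ given by $\nabla F(x(t))$ is surjective. By the Euler sequence, its kernel is an extension of $\varphi^*T_\cX$ by $\cO$, and so has vanishing $H^1$. The induced map on global sections is therefore surjective, and this map is the Jacobian of \eqref{main equation}.
\end{proof}

At almost all places, lines suffice.

\begin{lemma}\label{lines}
For all but finitely many places $v$, the hypersurface $\cX$ contains a free line defined over $K_v$.
\end{lemma}

\begin{proof}
By generic smoothness, the lines which are not free sweep out a proper closed subset of $\cX$; see \cite[Theorem II.3.11]{kollar96} and its proof. Let $\cX^0$ be the complement. For almost all finite $v$, the reduction of $\cX$ is smooth and every line in it which meets the reduction of $\cX^0$ is free. By the Lang--Weil estimate, for almost all $v$ the reduction of $\cX^0$ has a point $x_0$ over the residue field.

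The identity $F(x_0+tx_1)=0$ imposes homogeneous equations of degrees $1,2,\dots,d$ on $x_1$. Restrict $x_1$ to a hyperplane not containing $x_0$. Since $n-1>d(d+1)/2$, the Chevalley--Warning theorem provides a non-zero solution. The resulting line is free. By Lemma \ref{free lemma} and Hensel's lemma it lifts to a line over $K_v$, which is again free.
\end{proof}

For the remaining places we use the following theorem of Koll\'ar \cite[Theorem 1.4]{kollar99}. Let $Y$ be a smooth proper variety over a local field $k$ which is separably rationally connected over $\overline k$. Then for every $P\in Y(k)$ there is a $k$-morphism $\varphi:\PP^1\to Y$ with $\varphi(0)=P$ and $\varphi^*T_Y$ ample. This applies to $\cX$ over each $K_v$, since a Fano variety in characteristic zero is rationally connected \cite[Theorem V.2.13]{kollar96}.

\begin{proof}[Proof of Corollary \ref{curves}]
Let $S$ be a finite set of places, and let $P_v\in\cX(K_v)$ for $v\in S$. We may enlarge $S$ so that it contains the archimedean places and the exceptions in Lemma \ref{lines}. For $v\in S$, Koll\'ar's theorem gives a free $K_v$-morphism $\varphi_v$ with $\varphi_v(0)=P_v$, of degree $m_v$ say. For $v\notin S$, let $\varphi_v$ parametrise a free line and put $m_v=1$.

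Set $m=\prod_{v\in S}m_v$. For every $v$ the morphism $t\mapsto\varphi_v(t^{m/m_v})$ is free of degree $m$, so by Lemma \ref{free lemma} it is represented by a point $x_v(t)\in V_m^\circ(K_v)$. By Theorem \ref{main theorem} there exists $x(t)\in V_m^\circ(K)$ which is arbitrarily close to $x_v(t)$ for all $v\in S$. The absence of a common zero on $\PP^1$ is an open condition. Hence $x(t)$ defines a $K$-morphism $\varphi:\PP^1\to\cX$ of degree $m$, and $\varphi(0)$ is arbitrarily close to $P_v$ for each $v\in S$.
\end{proof}

\end{document}
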